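# Exponentially Small Capacities below the No-Cloning Threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** The quantum capacity of the depolarizing channel vanishes at error probability $p=1/4$, where the environment can reproduce the output of the receiver. The no-cloning bound, and every refinement of it known to us, approaches this point at best linearly. We prove a closed-form upper bound on the quantum and private capacities that decays as $\exp(-c/\sqrt{1-4p})$. At $p=0.24$ it limits the quantum capacity to $2.5\times10^{-4}$ qubits per channel use, where the no-cloning bound gives $0.04$.

The same decay holds for all qubit Pauli channels of full Kraus rank, and for the one-way secret key rate of the BB84 protocol as the error rate approaches $14.6\%$. The bounds follow from a new condition for one channel to be almost less noisy than another. It replaces the degrading map by a holomorphic family of maps that need not be positive.

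## I. Introduction

A private or quantum polar code sends its message over inputs that are good for the receiver and bad for the environment. Whether such inputs exist depends on the alignment of two polarized sets. Renes, Sutter and Hassani [1] studied alignment by comparing a channel with the quantum counterpart of another, and applied their conditions to wiretap, depolarizing and BB84 channels. Their conditions are specific to Arıkan's transform. Behind them lies a question about all codes: how much information can any encoding make good for one channel and bad for the other? For a quantum channel and its complement, the answers are the private capacity $P$ and the quantum capacity $Q$.

The standard test case is the qubit depolarizing channel $\Phi_p$, which applies each Pauli error with probability $p/3$. Hashing gives positive rates up to $p\approx0.189$ [2], and degenerate codes go slightly further [3, 4]. For $1/4\le p\le 3/4$ the channel is *antidegradable*, meaning that the environment can simulate the receiver, and both capacities vanish. For $p<1/4$ this leads to the no-cloning bound $Q(\Phi_p)\le1-4p$ [5, 6].

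That bound has been refined many times [7–12]. At high noise the refinements known to us take a convex hull with the point $(1/4,0)$, so they change only the slope with which the bound reaches zero.

The situation for the BB84 protocol with one-way postprocessing is similar. Secret key can be extracted up to an error rate of $12.9\%$ [13], and not at $\frac12-\frac1{2\sqrt2}\approx14.6\%$ [14]. The upper bounds in between [9, 15] again vanish linearly.

**Contributions.** In this article we show that these capacities vanish faster than every power of the distance to the threshold. For $\kappa>1$ define
$$
\omega(\kappa):=\frac{4\pi}{\ln 2}\left[\sinh\frac{\pi^2}{2\operatorname{arcosh}\kappa}\right]^{-1}. \tag{1}
$$
Our main result (Theorem IV.3) states that for $0<p<1/4$,
$$
Q(\Phi_p)\le\tfrac12\,\omega(\kappa_p),\qquad P(\Phi_p)\le\omega(\kappa_p),\qquad \kappa_p:=1+\frac{(1-4p)(9-8p)}{12p}. \tag{2}
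$$
As $p\to1/4$, both bounds are $\exp\big(-(c+o(1))/\sqrt{1-4p}\big)$ with $c=\pi^2\sqrt{3/56}\approx2.28$. No assumption is made on the code. We prove bounds of the same form for the BB84 protocol (Theorem IV.1), the BB84 channel (Theorem IV.6) and general Pauli channels (Theorem IV.7).

We do not decide whether these capacities are exactly zero before the no-cloning threshold. The bound (2) on $Q$ is useful by itself only for $p\gtrsim0.2$. At lower noise it improves earlier bounds through convexity (Remark IV.4).

The proof builds on the interpolation approach to monotonicity of relative entropy due to Uhlmann and Petz [16], which needs only a Schwarz inequality. We combine it with Stein's interpolation of analytic families of operators [17]. Complex interpolation was applied to data processing by Beigi [18]. As we recall it, Zhu and Wang [19] use a single non-positive map with a Schwarz-type property to prove that a particular channel has zero capacity.

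The new step is to let different maps satisfy the two Schwarz inequalities, one for $X^\dagger X$ and one for $XX^\dagger$. We then join these maps by a holomorphic family, at exponentially small cost.

**Structure.** Section II reduces the capacity bounds to a comparison of single channel uses. Section III proves two conditions for such a comparison. Section IV applies them to the BB84 protocol and to Pauli channels. Section V lists what remains open.

**Notation.** All systems are finite-dimensional, and $\mathcal L(A)$ denotes the operators on $A$. The logarithm $\log$ is binary, and $H_b$ is the binary entropy. A map is tacitly extended by the identity on any additional system. The adjoint of a channel $\Phi$ is $\Phi^*$, and its complement is $\Phi^{\mathsf c}$. The fidelity is $F(\rho,\sigma):=\|\sqrt\rho\sqrt\sigma\|_1$. For $\theta\in(0,1)$ let
$$
G_\theta(\rho,\sigma):=\operatorname{tr}[\rho^{1-\theta}\sigma^\theta]=\|\sigma^{\theta/2}\rho^{(1-\theta)/2}\|_2^2 .
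$$
The relative entropy is $D(\rho\|\sigma)=\lim_{\theta\downarrow0}-\frac1\theta\log G_\theta(\rho,\sigma)\in[0,\infty]$.

## II. Preliminaries

Throughout, $\Phi:A\to B$ and $\Psi:A\to E$ are channels with a common input. We assume that $\Phi(\mathbb 1)$ and $\Psi(\mathbb 1)$ are invertible, as they are in all our applications. A channel with classical input is treated as a quantum channel that first measures its input.

**Definition II.1** (Deficit). The *deficit* $\delta(\Phi,\Psi)$ is the smallest $\delta\in[0,\infty]$ such that
$$
D(\Phi(\rho)\|\Phi(\sigma))\le D(\Psi(\rho)\|\Psi(\sigma))+\delta
$$
for every system $S$ and all states $\rho,\sigma$ on $AS$.

Zero deficit is a version, with quantum side information, of the less noisy ordering used in [1]. Such orderings, their approximate forms and their consequences for capacities are studied in [20].

### A. Capacities

We use the following known formulas. In (i)–(iii), $B$ is the output of $\Phi$ and $E$ is the output of $\Phi^{\mathsf c}$.

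**Theorem II.2** (Capacity formulas).

(i) [21] $Q(\Phi)=\lim_n\frac1{2n}\sup\,[I(R;B^n)-I(R;E^n)]$, with the supremum over pure states on $RA^n$.

(ii) [21] $P(\Phi)=\lim_n\frac1n\sup\,[I(R;B^n)-I(R;E^n)]$, with the supremum over states on $RA^n$ that are classical on $R$.

(iii) [8] The quantum capacity assisted by symmetric side channels is $Q_{\rm ss}(\Phi)=\frac12\sup\,[I(R;BS)-I(R;ES)]$, with the supremum over all states on $RAS$. It is convex in $\Phi$, and $Q\le Q_{\rm ss}$ with equality for degradable channels.

(iv) [22] Suppose Alice holds i.i.d. classical variables $X^n$, and Bob's and Eve's states given $X=x$ are $\mathsf W(x)$ and $\mathsf V(x)$. The secret key rate with public communication from Alice to Bob is
$$
K_\to=\lim_n\tfrac1n\sup\,[I(R;B^n|T)-I(R;E^n|T)],
$$
with the supremum over classical variables $R,T$ generated from $X^n$.

**Proposition II.3.** With $\delta=\delta(\Phi,\Phi^{\mathsf c})$ we have $Q(\Phi)\le Q_{\rm ss}(\Phi)\le\delta/2$ and $P(\Phi)\le\delta$. In the setting of (iv), $K_\to\le\delta(\mathsf W,\mathsf V)$.

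*Proof.* Definition II.1, applied to $\rho_{RAS}$ and $\rho_R\otimes\rho_{AS}$, gives
$$
I(R;BS)\le I(R;ES)+\delta(\Phi,\Psi).
$$
This bounds $Q_{\rm ss}$. For $n$ uses, replace $\Phi$ by $\Psi$ one position at a time, taking the other $n-1$ outputs as $S$. This yields $I(R;B^n)\le I(R;E^n)+n\,\delta(\Phi,\Psi)$, which bounds $P$. Applying it for each value of $T$ bounds $K_\to$. ∎

### B. Pauli channels and the counterpart of the BSC

Label the Hermitian Pauli matrices by $g=(g_1,g_2)\in\mathbb Z_2^2$, with $\sigma_g\propto\sigma_X^{g_1}\sigma_Z^{g_2}$. We also write $1,2,3$ for the nonzero labels. The Pauli channel $\Phi(\rho)=\sum_gp_g\sigma_g\rho\sigma_g$ and its complement arise from the isometry
$$
U=\sum_gs_g\,\sigma_g\otimes|g\rangle^E,\qquad s_g:=\sqrt{p_g}. \tag{3}
$$
We have $\Phi^*(\sigma_a)=\lambda_a\sigma_a$, where $\lambda_0=1$ and $\lambda_1=p_0+p_1-p_2-p_3$, and cyclically for $\lambda_2,\lambda_3$.

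The counterpart $\mathrm{BSC}(q)^{\mathsf c}$ of the binary symmetric channel [1] is, up to a unitary, the pure-state channel
$$
x\mapsto|\varphi_x\rangle=\sqrt{1-q}\,|0\rangle+(-1)^x\sqrt q\,|1\rangle. \tag{4}
$$

## III. Comparison of two channels

Suppose $\Phi=\Theta\circ\Psi$ for some channel $\Theta$. Then $\Theta^*$ turns observables on $B$ into observables on $E$ without increasing their second moments. A non-Hermitian operator has two second moments, and we treat them separately.

**Definition III.1** (One-sided contractions). A linear map $T:\mathcal L(B)\to\mathcal L(E)$ is *left contractive* if
$$
\Psi^*\big(T(X)^\dagger T(X)\big)\le\Phi^*(X^\dagger X)
$$
for every system $S$ and every $X\in\mathcal L(BS)$. It is *right contractive* if instead
$$
\Psi^*\big(T(X)T(X)^\dagger\big)\le\Phi^*(XX^\dagger)
$$
for all such $X$.

Thus $T$ is right contractive exactly when $T^\sharp(X):=T(X^\dagger)^\dagger$ is left contractive. Both properties are unchanged if $T$ is multiplied by a phase.

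### A. Holomorphic families

Let $\mathbb S:=\{\zeta\in\mathbb C:0\le\operatorname{Re}\zeta\le1\}$.

**Theorem III.2** (Interpolation condition). Let $T_\zeta:\mathcal L(B)\to\mathcal L(E)$ be a family of linear maps that is bounded and continuous on $\mathbb S$ and holomorphic in its interior. Suppose that

1. $T_\zeta$ is left contractive for $\operatorname{Re}\zeta=0$,
2. $T_\zeta$ is right contractive for $\operatorname{Re}\zeta=1$,
3. $T_\zeta(\mathbb 1)=w(\zeta)\mathbb 1$ for a scalar function $w$.

Then for all $n$, all states $\rho,\sigma$ on $A^nS$ and all $\theta\in(0,1)$,
$$
|w(\theta)|^{2n}\,G_\theta\big(\Psi^{\otimes n}(\rho),\Psi^{\otimes n}(\sigma)\big)\le G_\theta\big(\Phi^{\otimes n}(\rho),\Phi^{\otimes n}(\sigma)\big). \tag{5}
$$
In particular, $\delta(\Phi,\Psi)\le\liminf_{\theta\downarrow0}-\frac2\theta\log|w(\theta)|$.

*Proof.* It suffices to treat $n=1$, because $S$ is arbitrary and the channels can be exchanged one at a time. By continuity we may take $\rho$ and $\sigma$ invertible. Their images $\rho_B,\sigma_B$ under $\Phi$ and $\rho_E,\sigma_E$ under $\Psi$ are then invertible states on $BS$ and $ES$, respectively. Define
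$$
X_\zeta:=\sigma_B^{(\theta-\zeta)/2}\rho_B^{(\zeta-\theta)/2},\qquad f(\zeta):=\sigma_E^{\zeta/2}\,T_\zeta(X_\zeta)\,\rho_E^{(1-\zeta)/2}.
$$
The function $f$ is bounded and continuous on $\mathbb S$ and holomorphic inside. Imaginary powers of invertible states are unitary. Hence for $\operatorname{Re}\zeta=0$, left contractivity gives
$$
\|f(\zeta)\|_2^2=\operatorname{tr}\big[\rho_E\,T_\zeta(X_\zeta)^\dagger T_\zeta(X_\zeta)\big]\le\operatorname{tr}\big[\rho_BX_\zeta^\dagger X_\zeta\big]=G_\theta(\rho_B,\sigma_B).
$$
For $\operatorname{Re}\zeta=1$, right contractivity gives
$$
\|f(\zeta)\|_2^2=\operatorname{tr}\big[\sigma_E\,T_\zeta(X_\zeta)T_\zeta(X_\zeta)^\dagger\big]\le\operatorname{tr}\big[\sigma_BX_\zeta X_\zeta^\dagger\big]=G_\theta(\rho_B,\sigma_B).
$$
By the three-lines theorem the same bound holds at $\zeta=\theta$. There $X_\theta=\mathbb 1$, so $\|f(\theta)\|_2^2=|w(\theta)|^2G_\theta(\rho_E,\sigma_E)$. This proves (5). The last claim follows by applying $-\frac1\theta\log$ and letting $\theta\downarrow0$. ∎

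### B. Two discs

For $\Psi=\Phi^{\mathsf c}$, a unital map that is contractive on both sides forces the capacities to vanish. In our applications, each property holds separately on a disc of maps below the no-cloning threshold, and the two discs nearly touch.

**Theorem III.3** (Two-disc condition). Let $T(v)=T^{(0)}+vT^{(1)}$, $v\in\mathbb C$, be a complex line of unital maps $\mathcal L(B)\to\mathcal L(E)$, and let $c>r>0$. Suppose that $T(v)$ is left contractive for $|v-c|\le r$ and right contractive for $|v+c|\le r$. Then
$$
\delta(\Phi,\Psi)\le\omega(c/r).
$$

*Proof.* Put $\alpha:=\operatorname{arcosh}(c/r)$ and $a:=r\sinh\alpha$, and define
$$
v(\zeta):=a\tanh\big(\alpha(\tfrac12-\zeta)\big),\qquad\text{so that}\qquad\frac{a+v(\zeta)}{a-v(\zeta)}=e^{\alpha(1-2\zeta)}. \tag{6}
$$
The set $|a+v|=e^{\pm\alpha}|a-v|$ is the circle with center $\pm a\coth\alpha=\pm c$ and radius $a/\sinh\alpha=r$. Therefore $T(v(\zeta))$ is left contractive for $\operatorname{Re}\zeta=0$ and right contractive for $\operatorname{Re}\zeta=1$.

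The only singularities of $v$ are simple poles at $\zeta=\frac12\pm i\frac{(2j+1)\pi}{2\alpha}$, $j\ge0$. We cancel them with a Blaschke product for the strip. With $x:=\pi^2/(2\alpha)$, let
$$
w(\zeta):=\prod_{j\ge0}\frac{\cosh((2j+1)x)-\sin\pi\zeta}{\cosh((2j+1)x)+\sin\pi\zeta}. \tag{7}
$$
On $\mathbb S$ we have $\operatorname{Re}\sin\pi\zeta\ge0$, with equality on the boundary. So the product converges locally uniformly, $|w|\le1$ on $\mathbb S$, and $|w|=1$ on the boundary. Since $\sin\pi(\frac12+iy)=\cosh\pi y$, the function $w$ vanishes at every pole of $v$. Thus $wv$ is holomorphic.

The function $wv$ is also bounded. Indeed, $v$ has period $i\pi/\alpha$, so it is bounded on the boundary of $\mathbb S$ and on the segments $\operatorname{Im}\zeta\in\frac\pi\alpha\mathbb Z$. The maximum principle on the resulting rectangles then bounds $wv$.

Consequently $T_\zeta:=w(\zeta)\,T(v(\zeta))$ satisfies the assumptions of Theorem III.2. Differentiating (7) at zero gives
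$$
\lim_{\theta\downarrow0}-\frac2\theta\ln w(\theta)=\sum_{j\ge0}\frac{4\pi}{\cosh((2j+1)x)}\le8\pi\sum_{j\ge0}e^{-(2j+1)x}=\frac{4\pi}{\sinh x}.
$$
Dividing by $\ln2$ gives (1). ∎

If the relative gap between the discs is $\varepsilon$, then $\alpha$ is of order $\sqrt\varepsilon$. The nearest pole lies at distance of order $1/\sqrt\varepsilon$ along the strip, and its effect decays exponentially with this distance. This accounts for the decay in (2).

The same family gives a relation between fidelities for every encoding.

**Corollary III.4** (Finite blocklength). Under the assumptions of Theorem III.3, with $\omega=\omega(c/r)$, all states $\rho_0,\rho_1$ on $A^nS$ satisfy
$$
F\big(\Phi^{\otimes n}(\rho_0),\Phi^{\otimes n}(\rho_1)\big)\ge2^{-n\omega/2}\,F\big(\Psi^{\otimes n}(\rho_0),\Psi^{\otimes n}(\rho_1)\big)^2 .
$$

*Proof.* We have $F^2\le G_{1/2}\le F$, where the first inequality is Hölder's inequality for $\rho^{1/4}\cdot\rho^{1/4}\sigma^{1/4}\cdot\sigma^{1/4}$. By (5) it remains to estimate $w(\frac12)=\prod_j\tanh^2\frac{(2j+1)x}2$. Expanding the logarithm and using $\sinh kx\ge k\sinh x$,
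$$
-2\ln w(\tfrac12)=\sum_{k\ \mathrm{odd}}\frac4{k\sinh kx}\le\frac{\pi^2}{2\sinh x}\le\frac{\omega\ln2}2. \qquad ∎
$$

Synthesized channels are a special case, with the earlier encoder inputs stored in $S$. So for $n\le2/\omega$, no input of any transform is both good for $\Phi$ (fidelity at most $1/4$) and bad for $\Psi$ (fidelity at least $3/4$).

## IV. Applications

### A. The BB84 protocol

For $q_X,q_Z\in(0,\frac12)$ put $\lambda:=1-2q_X$, $\mu:=1-2q_Z$ and
$$
\kappa(q_X,q_Z):=\frac{\lambda\mu}{\sqrt{(1-\lambda^2)(1-\mu^2)}}.
$$
This exceeds one exactly when $\lambda^2+\mu^2>1$.

**Theorem IV.1** (One-way key rate of BB84). If $\kappa(q_X,q_Z)>1$, then
$$
\delta\big(\mathrm{BSC}(q_X),\mathrm{BSC}(q_Z)^{\mathsf c}\big)\le\omega(\kappa(q_X,q_Z)).
$$
In particular, at error rate $0<q<\frac12-\frac1{2\sqrt2}$, the one-way key rate of BB84 per sifted bit satisfies
$$
K_\to(q)\le\omega\!\left(\frac{(1-2q)^2}{4q(1-q)}\right). \tag{8}
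$$

*Proof.* Let $\Phi=\mathrm{BSC}(q_X)$ and $\Psi=\mathrm{BSC}(q_Z)^{\mathsf c}$. Put $m:=\lambda/\sqrt{1-\mu^2}$ and
$$
O_v:=m(1+v)|0\rangle\langle1|+m(1-v)|1\rangle\langle0|.
$$
Decomposing $O_v|\varphi_x\rangle$ along $|\varphi_x\rangle$ and its orthogonal complement gives
$$
\langle\varphi_x|O_v|\varphi_x\rangle=(-1)^x\lambda,\qquad\|O_v\varphi_x\|^2=\lambda^2+m^2|v-\mu|^2. \tag{9}
$$
Define $T(v)$ by $\mathbb 1\mapsto\mathbb 1$, $\sigma_Z\mapsto O_v$ and $\sigma_X,\sigma_Y\mapsto0$.

Both $T(v)$ and $\Phi^*$ are unchanged if their argument is first pinched to the diagonal of $B$. The pinching satisfies the Schwarz inequality, so it suffices to test left contractivity on $X=\mathbb 1\otimes X_0+\sigma_Z\otimes X_1$. By (9),
$$
\Phi^*(X^\dagger X)-\Psi^*\big(T(v)(X)^\dagger\,T(v)(X)\big)=\big(1-\lambda^2-m^2|v-\mu|^2\big)\,\mathbb 1\otimes X_1^\dagger X_1 .
$$
Hence $T(v)$ is left contractive for $|v-\mu|\le r:=\sqrt{1-\lambda^2}/m$. Since $T(v)^\sharp=T(-\bar v)$, it is right contractive for $|v+\mu|\le r$. As $\mu/r=\kappa(q_X,q_Z)$, Theorem III.3 proves the first claim.

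For (8), let Eve apply independent bit and phase flips with probability $q$ and keep the purification. This attack produces error rate $q$ in both bases. In either basis, Bob receives Alice's bit through $\mathrm{BSC}(q)$. Eve receives it through the channel (4), together with an error flag that is independent of Alice's data. Proposition II.3 completes the proof. ∎

Table I compares (8) with the bound $H_b(\frac12-2q(1-q))-H_b(2q(1-q))$ of [9].

| $q$ | 0.12 | 0.125 | 0.13 | 0.135 | 0.14 | 0.145 |
|---|---|---|---|---|---|---|
| Bound of [9] | 0.123 | 0.099 | 0.076 | 0.052 | 0.029 | 0.0065 |
| Bound (8) | 0.097 | 0.046 | 0.016 | 0.0030 | $1.2\times10^{-4}$ | $6\times10^{-11}$ |

*Table I. Upper bounds on the one-way key rate of BB84. The last row is rounded up.*

### B. The depolarizing channel

For a Pauli channel $\Phi$ with all $p_g>0$ and $\Psi=\Phi^{\mathsf c}$, contractivity can be checked on $4\times4$ matrices. Define phases $\phi(h,g)$ by $\sigma_h\sigma_{h+g}=\phi(h,g)\sigma_g$. They satisfy $\phi(g,h)=\overline{\phi(h,g)}$ and $\phi(h,h)=1$. To a matrix $C=(C_{h,g})$ we associate a map $T_C$ and four vectors $e_a\in\mathbb C^4$:
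$$
T_C(\sigma_a):=\sum_hC_{h,h+a}\,\phi(h,h+a)\,|h\rangle\langle h+a|,\qquad e_a(h):=C_{h,h+a}\,s_{h+a}. \tag{10}
$$
Let $\Gamma(C):=(\langle e_a,e_b\rangle)_{a,b}$ and $\Lambda:=(\lambda_{a+b})_{a,b}$.

**Proposition IV.2.** The map $T_C$ is left contractive if $\Gamma(C)\le\Lambda$, and right contractive if $\Gamma(C^\dagger)\le\Lambda$.

*Proof.* From (3) and (10),
$$
(\mathbb 1\otimes T_C(\sigma_a))\,U=\sum_he_a(h)\,\sigma_h\sigma_a\otimes|h\rangle .
$$
Therefore $\Psi^*(T_C(\sigma_a)^\dagger T_C(\sigma_b))=\langle e_a,e_b\rangle\sigma_a\sigma_b$, whereas $\Phi^*(\sigma_a\sigma_b)=\lambda_{a+b}\sigma_a\sigma_b$. Write $X=\sum_aY_a$ with $Y_a=\sigma_a\otimes X_a$. Then
$$
\Phi^*(X^\dagger X)-\Psi^*\big(T_C(X)^\dagger T_C(X)\big)=\sum_{a,b}\big(\Lambda-\Gamma(C)\big)_{a,b}\,Y_a^\dagger Y_b ,
$$
which is positive semidefinite if $\Gamma(C)\le\Lambda$. The second claim follows from $T_C^\sharp=T_{C^\dagger}$. ∎

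If $C$ has unit diagonal, then $T_C$ is unital and $e_0=(s_h)_h$ is a unit vector. If in addition
$$
\langle e_0,e_a\rangle=\lambda_a\qquad(a=1,2,3), \tag{11}
$$
then row and column $0$ of $\Lambda-\Gamma(C)$ vanish. Only the remaining $3\times3$ block needs to be checked.

**Theorem IV.3** (Depolarizing channel). For $0<p<1/4$ we have $\delta(\Phi_p,\Phi_p^{\mathsf c})\le\omega(\kappa_p)$, with $\kappa_p$ as in (2). Consequently
$$
Q(\Phi_p)\le Q_{\rm ss}(\Phi_p)\le\tfrac12\omega(\kappa_p)\qquad\text{and}\qquad P(\Phi_p)\le\omega(\kappa_p).
$$

*Proof.* Put $s:=\sqrt{1-p}$ and $t:=\sqrt{p/3}$. Then $s^2+3t^2=1$, and $\lambda_a=\lambda:=1-4t^2$ for $a\ne0$. Let $m$ be a real number to be chosen below, and define $z$ by $2mst+2zt^2=\lambda$. Let $C(v)$ have unit diagonal and entries
$$
C_{0,i}=m+v,\qquad C_{i,0}=m-v,\qquad C_{i,j}=z\qquad(i\ne j\in\{1,2,3\}).
$$
Then $C(v)^\dagger=C(-\bar v)$ and
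$$
e_1=\big((m+v)t,\ (m-v)s,\ zt,\ zt\big).
$$
The vectors $e_2,e_3$ arise by permuting the last three entries. Condition (11) holds by the choice of $z$.

The $3\times3$ blocks of $\Gamma(C(v))$ and $\Lambda$ are invariant under permutations, so they have the same two eigenspaces. We compare them on each.

On the vectors with coordinate sum zero, the eigenvalues are $|(m-v)s-zt|^2$ and $1-\lambda=4t^2$. Substituting $zt=\frac\lambda{2t}-ms$, the required inequality becomes
$$
|v-c_1|\le r_1,\qquad c_1:=2m-\frac\lambda{2st},\qquad r_1:=\frac{2t}s. \tag{12}
$$

On the vector $(1,1,1)$, the eigenvalue of $\Lambda$ is $1+2\lambda$. That of $\Gamma$ is the squared norm of $\big(\sqrt3(m+v)t,\ (m-v)s+2zt\big)$. In the orthonormal basis $(s,\sqrt3t)$, $(-\sqrt3t,s)$, this vector has components $\sqrt3\lambda$ and $\lambda s/t-m-v$. Since $1+2\lambda-3\lambda^2=16s^2t^2$, the required inequality becomes
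$$
|v-c_2|\le r_2,\qquad c_2:=\frac{\lambda s}t-m,\qquad r_2:=4st. \tag{13}
$$

Choose $m$ such that $c_1-r_1=c_2-r_2$. We have $r_1\le r_2$ because $s^2\ge\frac12$, so the disc (12) lies inside the disc (13). By Proposition IV.2, $T_{C(v)}$ is left contractive for $|v-c_1|\le r_1$ and right contractive for $|v+c_1|\le r_1$.

Finally, $m$ cancels in the combination
$$
3(c_1-r_1)=(c_1-r_1)+2(c_2-r_2)=\frac{\lambda(4s^2-1)-4t^2-16s^2t^2}{2st}=\frac{(1-4p)(9-8p)}{6st}.
$$
Dividing by $3r_1$ shows that $c_1/r_1=\kappa_p$. Theorem III.3 and Proposition II.3 give the assertion. ∎

| $p$ | 0.20 | 0.21 | 0.22 | 0.23 | 0.24 | 0.245 | 0.249 |
|---|---|---|---|---|---|---|---|
| $1-4p$ | 0.20 | 0.16 | 0.12 | 0.08 | 0.04 | 0.02 | 0.004 |
| $\frac12\omega(\kappa_p)$ | 0.173 | 0.091 | 0.036 | 0.0076 | $2.5\times10^{-4}$ | $2.1\times10^{-6}$ | $5\times10^{-15}$ |

*Table II. Upper bounds on the quantum capacity of the depolarizing channel. The last row is rounded up.*

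**Remark IV.4** (Lower noise). Let $b>0$ be any upper bound on $Q_{\rm ss}(\Phi_{p'})$ with $p'<1/4$, such as the capacity of a degradable extension [9, 12]. Convexity of $Q_{\rm ss}$ gives the usual chord from $(p',b)$ to $(1/4,0)$. Since $\omega(\kappa_p)=o(1-4p)$, Theorem IV.3 and convexity improve strictly on this chord at every interior point. For example, joining $(0,1)$ to $(0.22,0.036)$ gives $Q(\Phi_p)\le1-4.38\,p$ for all $p\le0.22$.

**Remark IV.5** (A single private bit). Corollary III.4 also restricts codes of vanishing rate. At $p=0.245$, no code of length at most $4\times10^5$ contains two states whose fidelity is at most $1/4$ for the receiver and at least $3/4$ for the environment.

### C. The BB84 channel

**Theorem IV.6** (Independent bit and phase flips). Let $\Phi$ apply $\sigma_X$ and $\sigma_Z$ independently with probabilities $q_X,q_Z\in(0,\frac12)$. If $\kappa=\kappa(q_X,q_Z)>1$, then $Q(\Phi)\le\omega(\kappa)$ and $P(\Phi)\le2\omega(\kappa)$.

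*Proof.* The vector $(s_g)_g$ is a tensor product over $g=(g_1,g_2)$, and
$$
\Lambda=\begin{pmatrix}1&\mu\\\mu&1\end{pmatrix}\otimes\begin{pmatrix}1&\lambda\\\lambda&1\end{pmatrix}.
$$
Let $v$ and $w$ be the functions (6) and (7) for the discs in Theorem IV.1, and set $C_2(\zeta):=w(\zeta)(\mathbb 1+O_{v(\zeta)})$. Define $C_1(\zeta)$ in the same way with $q_X$ and $q_Z$ exchanged. This exchange leaves $\kappa$, and hence $w$, unchanged.

For $C=C_1\otimes C_2$, the matrix $\Gamma(C)$ is a tensor product. Its second factor is $|w|^2$ times the Gram matrix of $\varphi_0$ and $O_v\varphi_0$. By (9), for $\operatorname{Re}\zeta=0$ this is at most the second factor of $\Lambda$. The same holds for the first factors, so $\Gamma(C)\le\Lambda$. In the same way, $\Gamma(C^\dagger)\le\Lambda$ for $\operatorname{Re}\zeta=1$.

Since $T_C(\mathbb 1)=w^2\mathbb 1$, Theorem III.2 gives $\delta(\Phi,\Phi^{\mathsf c})\le2\omega(\kappa)$, and Proposition II.3 applies. ∎

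### D. General Pauli channels

After applying a Pauli unitary we may assume that $p_0$ is the largest probability. The distance to the no-cloning threshold [6] is then measured by
$$
\varepsilon:=\sqrt{p_0}-\sqrt{p_1}-\sqrt{p_2}-\sqrt{p_3}.
$$

**Theorem IV.7** (Pauli channels of full rank). Let $t:=\min_g\sqrt{p_g}$ and suppose that $0<\varepsilon<t^3/3$. Then $2Q(\Phi)$ and $P(\Phi)$ are at most
$$
\omega\big((1-3\varepsilon/t^3)^{-1/2}\big).
$$
For $t$ bounded away from zero, this is $\exp(-\Omega(1/\sqrt\varepsilon))$ as $\varepsilon\to0$.

*Proof.* Put $\mu_a:=\sum_hs_hs_{h+a}$ and $\eta_a:=\mu_a/\lambda_a$, so that $\eta_0=1$. We have $\mu_1\ge2s_0t$ and
$$
\lambda_1-\mu_1=(s_0-s_1)^2-(s_2+s_3)^2=\varepsilon\,(s_0-s_1+s_2+s_3)\in[0,2s_0\varepsilon].
$$
The same holds for $a=2,3$. Hence $1-\varepsilon/t\le\eta_a\le1$ for all $a$.

Define
$$
C(v)_{h,g}:=\eta_{h+g}^{-1}\big(1+v(\mathbf 1_{h=0}-\mathbf 1_{g=0})\big).
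$$
This matrix has unit diagonal, and $C(v)^\dagger=C(-\bar v)$. For $a\ne0$ we have $\eta_ae_a=f_a+vd_a$, where $f_a(h):=s_{h+a}$ and $d_a:=s_a|0\rangle-s_0|a\rangle$. Since $\langle e_0,d_a\rangle=0$, condition (11) holds.

For $a,b\ne0$ we obtain
$$
\eta_a\eta_b\,\big(\Gamma(C(v))-\Lambda\big)_{a,b}=K_{a,b}-2(\operatorname{Re}v)\,M_{a,b}+|v|^2N_{a,b},
$$
where
$$
K_{a,b}=\lambda_{a+b}(\eta_{a+b}-\eta_a\eta_b),\qquad M_{a,b}=s_0s_{a+b}-s_as_b,\qquad N_{a,b}=s_as_b+s_0^2\,\mathbf 1_{a=b}.
$$
We bound these three matrices in turn.

- The entries of $K$ are at most $2\varepsilon/t$ in modulus, so $K\le(6\varepsilon/t)\mathbb 1$.
- The largest eigenvalue of $N$ is $\sum_gs_g^2=1$.
- The matrix $M/s_0$ is a Schur complement of the $4\times4$ matrix $(s_{a+b})_{a,b}$. The latter has eigenvalues $\sum_gs_g$ and $\varepsilon+2s_i$, $i=1,2,3$, all at least $2t$. Hence $M\ge2s_0t\,\mathbb 1\ge\sqrt2\,t\,\mathbb 1$, because $\varepsilon>0$ implies $s_0^2\ge\frac12$.

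It follows that $\Gamma(C(v))\le\Lambda$ whenever $6\varepsilon/t-2\sqrt2\,t\operatorname{Re}v+|v|^2\le0$. This is the disc with center $\sqrt2\,t$ and radius $\sqrt2\,t\sqrt{1-3\varepsilon/t^3}$. Proposition IV.2, Theorem III.3 and Proposition II.3 complete the proof. ∎

Some assumption on the $p_g$ is necessary. The dephasing channel has $p_2=p_3=0$, and its quantum capacity $1-H_b(p_1)$ is of order $\varepsilon^2$.

## V. Conclusion

We gave a condition, checked on a single channel use, under which one channel is less noisy than another up to an exponentially small deficit. For qubit Pauli channels of full rank and for the BB84 protocol, it replaces the linear no-cloning bound by one of order $\exp(-c/\sqrt\varepsilon)$ at distance $\varepsilon$ from the threshold. For instance, no code, however degenerate, achieves a quantum rate above $0.0076$ on the depolarizing channel at $p=0.23$.

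Whether $Q(\Phi_p)=0$ for some $p<1/4$ remains open. Our argument allows arbitrary quantum side information at each channel use, so it does not exploit the fact that the other outputs are noisy as well. It would also be of interest to optimize over all families allowed by Theorem III.2, and to treat bosonic channels.

## References

1. J. M. Renes, D. Sutter and S. H. Hassani, *Alignment of polarized sets*, arXiv:1411.7925.
2. C. H. Bennett, D. P. DiVincenzo, J. A. Smolin and W. K. Wootters, Phys. Rev. A **54**, 3824 (1996).
3. D. P. DiVincenzo, P. W. Shor and J. A. Smolin, Phys. Rev. A **57**, 830 (1998).
4. J. Fern and K. B. Whaley, Phys. Rev. A **78**, 062335 (2008).
5. D. Bruß, D. P. DiVincenzo, A. Ekert, C. A. Fuchs, C. Macchiavello and J. A. Smolin, Phys. Rev. A **57**, 2368 (1998).
6. N. J. Cerf, Phys. Rev. Lett. **84**, 4497 (2000).
7. E. M. Rains, Phys. Rev. A **60**, 179 (1999).
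8. G. Smith, J. A. Smolin and A. Winter, IEEE Trans. Inf. Theory **54**, 4208 (2008).
9. G. Smith and J. A. Smolin, *Additive extensions of a quantum channel*, Proc. IEEE Information Theory Workshop (2008).
10. D. Sutter, V. B. Scholz, A. Winter and R. Renner, IEEE Trans. Inf. Theory **63**, 7832 (2017).
11. F. Leditzky, N. Datta and G. Smith, IEEE Trans. Inf. Theory **64**, 4689 (2018).
12. M. Fanizza, F. Kianvash and V. Giovannetti, Phys. Rev. Lett. **125**, 020503 (2020); F. Kianvash, M. Fanizza and V. Giovannetti, Quantum **6**, 647 (2022).
13. G. Smith, J. M. Renes and J. A. Smolin, Phys. Rev. Lett. **100**, 170502 (2008).
14. C. A. Fuchs, N. Gisin, R. B. Griffiths, C.-S. Niu and A. Peres, Phys. Rev. A **56**, 1163 (1997).
15. T. Moroder, M. Curty and N. Lütkenhaus, Phys. Rev. A **74**, 052301 (2006).
16. A. Uhlmann, Commun. Math. Phys. **54**, 21 (1977); D. Petz, Rep. Math. Phys. **23**, 57 (1986).
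17. E. M. Stein, Trans. Amer. Math. Soc. **83**, 482 (1956).
18. S. Beigi, J. Math. Phys. **54**, 122202 (2013).
19. C. Zhu and X. Wang, *Quantum incapacity beyond no-cloning and PPT mechanism*, preprint (2026). Cited from memory; no result of it is used.
20. S. Watanabe, Phys. Rev. A **85**, 012326 (2012); A. Cross, K. Li and G. Smith, Phys. Rev. Lett. **118**, 040501 (2017); C. Hirche, C. Rouzé and D. Stilck França, Quantum **6**, 862 (2022); C. Hirche and F. Leditzky, IEEE Trans. Inf. Theory **69**, 283 (2023).
21. I. Devetak, IEEE Trans. Inf. Theory **51**, 44 (2005).
22. I. Devetak and A. Winter, Proc. R. Soc. A **461**, 207 (2005).
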